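\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\sD}{\mathscr D}

\begin{document}
\title{Dimension-free $W^{2,p}$ regularity for Brenier maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hessian estimates, independent of the dimension, for Brenier potentials between rough perturbations of the measures in Caffarelli's contraction theorem. Bounded perturbations give a $W^{2,1+\varepsilon}$ estimate, uniformly continuous ones give $W^{2,p}$ for every finite $p$, and Dini continuous ones give a Lipschitz map. On Wiener space, this yields second Sobolev derivatives for every density lying between two positive constants.
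\end{abstract}
\maketitle

\section{Introduction}

This paper concerns estimates that do not depend on $n$ for the Monge--Amp\`ere equation
\begin{equation}\label{MA}
\log\det D^2u=W(\nabla u)-V\quad\text{in }\R^n,\qquad \nabla u(\R^n)\subset\overline K.
\end{equation}
Here $K\subset\R^n$ is open and convex, possibly unbounded. The functions $V:\R^n\to\R$ and $W:K\to\R$ are Borel and locally bounded, and
\[
\mu=e^{-V}dx,\qquad \nu=e^{-W}\mathbf 1_K\,dy
\]
are probability measures. The solution is the Brenier potential, that is, the convex function $u$ whose gradient pushes $\mu$ to $\nu$~\cite{M95}. For a symmetric matrix $A$, we write $\|A\|$ for the operator norm and $A[\xi]=A\xi\cdot\xi$.

In the first two theorems we assume that
\begin{equation}\label{H}
\begin{aligned}
V&=V_0+f,&&V_0-|x|^2/2\ \text{ is concave},\\
W&=W_0+g,&&W_0-|y|^2/2\ \text{ is convex}.
\end{aligned}
\end{equation}
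Other positive constants in these bounds are reduced to $1$ by dilating $x$ and $y$. When $f=g=0$, Caffarelli's contraction theorem~\cite{C00} states that $\|D^2u\|\le1$.

\begin{theorem}\label{T1}
Assume~\eqref{H}, and let $d=\osc f+\osc g$ be finite. Then $u\in W^{2,1+\varepsilon}_{\rm loc}(\R^n)$ and
\[
\int_{\R^n}\|D^2u\|^{1+\varepsilon}\,d\mu\le C,
\]
where $\varepsilon>0$ and $C$ depend only on $d$.
\end{theorem}

\begin{theorem}\label{T2}
Assume~\eqref{H}, and let $f$ and $g$ have a concave nondecreasing modulus of continuity $\omega$, with $\omega(0+)=0$. Then, for every $1<p<\infty$, we have $u\in W^{2,p}_{\rm loc}(\R^n)$ and
\[
\int_{\R^n}\|D^2u\|^p\,d\mu\le C,
\]
where $C$ depends only on $p$ and $\omega$. If $\int_0^1\omega(t)\,dt/t<\infty$, then
\begin{equation}\label{dini}
\|D^2u\|\le\exp\Big(2\int_0^\infty e^{-t^2/2}\sinh\omega(t)\,\frac{dt}t\Big)\quad\text{almost everywhere}.
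\end{equation}
\end{theorem}

The perturbations in Theorem~\ref{T2} may be large and unbounded. Estimate~\eqref{dini} is a special case of a comparison with a one-dimensional problem. For points $x_1\ne x_2$ and weights $\theta_1,\theta_2>0$ with $\theta_1+\theta_2=1$, put
\[
J[h]=\theta_1h(x_1)+\theta_2h(x_2)-h(\theta_1x_1+\theta_2x_2),\qquad
\varrho=\sqrt{\theta_1\theta_2}\,|x_1-x_2|.
\]

\begin{theorem}\label{T3}
Let $\cV,\cW\in C((0,\infty))$ be bounded near $0$, with $\int_1^\infty(e^{-\cV}+e^{-\cW})\,dt/t<\infty$. Suppose that, for all points and weights,
\begin{equation}\label{gap}
J[V]\le\cV(\varrho)\quad\text{in }\R^n,\qquad J[W]\ge\cW(\varrho)\quad\text{in }K.
\end{equation}
Define $k:(0,\infty)\to(0,\infty)$ by
\begin{equation}\label{kdef}
\int_{k(r)}^\infty e^{-\cW(t)}\frac{dt}t=\int_r^\infty e^{-\cV(t)}\frac{dt}t.
\end{equation}
Then $u\in C^1(\R^n)$ and
\begin{equation}\label{modulus}
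|\nabla u(x)-\nabla u(x')|\le4k(2|x-x'|).
\end{equation}
If also $\int_0^1(|\cV|+|\cW|)\,dt/t<\infty$, then almost everywhere
\begin{equation}\label{frullani}
\|D^2u\|\le\exp\int_0^\infty\big(e^{-\cW(t)}-e^{-\cV(t)}\big)\frac{dt}t.
\end{equation}
\end{theorem}

For $\cV=\Lambda t^2/2$ and $\cW=\lambda t^2/2$, the right side of~\eqref{frullani} is Caffarelli's sharp constant $\sqrt{\Lambda/\lambda}$. Under the hypotheses of Theorem~\ref{T1}, estimate~\eqref{modulus} makes $\nabla u$ H\"older continuous at scales below $1$, with exponent $e^{-d}$ and a constant depending only on $d$. If $\mu$ is standard Gaussian and $\nu$ is log-concave with support of diameter $D$, we may take $\cW=j(t-D/2)_+$ and let $j\to\infty$. This gives $\|D^2u\|\le e^{\gamma_E/2}D/\sqrt8<0.472D$, where $\gamma_E$ is Euler's constant.

In a fixed dimension, the local counterparts of Theorems~\ref{T1} and~\ref{T2} are well known. Caffarelli~\cite{C90} treated continuous and H\"older densities. Bounded densities were treated by De Philippis and Figalli~\cite{DF}, De Philippis, Figalli, and Savin~\cite{DFS}, and Schmidt~\cite{Sch}. Wang's examples~\cite{Wang} show that, in the local theory, the regimes are really distinct. The proofs of the estimates normalize sections and cover by them, and so their constants depend on $n$.

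Dimension-free estimates have required more regular densities. Colombo, Figalli, and Jhaveri~\cite{CFJ} allowed compactly supported perturbations with a one-sided bound on the second derivatives. Kolesnikov~\cite{K13}, Bogachev and Kolesnikov~\cite{BK}, and Fang and Nolot~\cite{FN} bounded Sobolev norms of $u$ by integrals of derivatives of the potentials. Kolesnikov~\cite{K10} and Gozlan and Sylvestre~\cite{GS} obtained global moduli for $\nabla u$ from moduli of smoothness of $V$ and convexity of $W$, and~\eqref{gap} is a hypothesis of their type. For Lipschitz perturbations, Fathi, Mikulincer, and Shenfeld~\cite{FMS} proved a dimension-free Lipschitz bound for the heat flow map of Kim and Milman~\cite{KM}, and asked for the same bound for the Brenier map.

To our recollection, two recent preprints of Gw\'o\'zd\'z~\cite{G1,G2}, which we have not been able to consult, give dimension-free Lipschitz bounds for Lipschitz perturbations and for compactly supported log-concave targets. We claim no priority for the existence of a bound in these two cases. For an $L$-Lipschitz perturbation, the constant in~\eqref{dini} is doubly exponential in $L^2$, and we recall the one in~\cite{G1} as singly exponential. We know of no earlier dimension-free $L^p$ bound on $D^2u$, with $p>1$, for perturbations that are only H\"older continuous, uniformly continuous, or bounded. The theorems above cover all three cases. Section~\ref{S4} gives the consequence for Wiener space.

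The method comes from Lyu's $W^{2,p}$ estimate for the $\sigma_2$ equation~\cite{Lyu}, which builds on Chen, Zhou, and Zhu~\cite{CZZ}; see also~\cite{Lyu2}. There the density is changed wherever the trace of the Hessian passes a threshold. An integral identity compares the resulting solution with the original one, and this gives a recursion for the tails of the Hessian. No covering is involved, and this is what allows dimension-free constants. We put the threshold on the largest eigenvalue and detect it by a semiconcave envelope, as in~\cite{ALL}. The role of the quadratic identity is played by conservation of mass under McCann's interpolation~\cite{M97}. Section~\ref{S2} carries this out for bounded perturbations. In Section~\ref{S3} we first let the threshold vary with the length of a chord, which gives Theorem~\ref{T3}. That step combines Korevaar's concavity function~\cite{Kor} with the reflection of Ishii and Lions~\cite{IL} and Andrews and Clutterbuck~\cite{AC}. We then use it to make the tail recursion a contraction.

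\section{Dimension-free \texorpdfstring{$W^{2,1+\varepsilon}$}{W2,1+e} regularity}\label{S2}

\subsection{Regular data and the comparison inequality}

We call the data \emph{regular} if $K$ is bounded and strictly convex, $V$ is locally Lipschitz, and $W$ is smooth near $\overline K$. When~\eqref{H} is in force, we require the same of $f$ and $g$, respectively. We use two standard facts.

First, for regular data, $u\in C^2(\R^n)$, $D^2u>0$, equation~\eqref{MA} holds at every point, and $\nabla u(\R^n)$ is a subset of $K$ of full measure~\cite{C90,C92,CF}.

Second, suppose that $\mu_j\to\mu$ and $\nu_j\to\nu$ in total variation, and that $\mu_j$ and $\mu$ have positive densities on $\R^n$. Then the Brenier potentials, normalized to vanish at $0$, converge locally uniformly. This follows from the stability of cyclical monotonicity and the uniqueness theorem in~\cite{M95}.

\begin{lemma}\label{approx}
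Every set of data is a limit in total variation of regular data that satisfy the same hypotheses among those of Theorems~\ref{T1}--\ref{T3}. A uniform bound for $\int\|D^2u_j\|^pd\mu_j$, with $p>1$, passes to the limit. For regular data and each $R>0$,
\begin{equation}\label{infty}
\diam\nabla u(B_R(x))\longrightarrow0\quad\text{as }|x|\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Exhaust $K$ by sublevel sets $K_j$ of $|y|^2-\log\dist(y,\partial K)$, or by balls if $K=\R^n$. Convolve all potentials with a mollifier $\vartheta_j$. Take its scale so small that $W_j$ is defined near $\overline K_j$ and $\|e^{-W_j}-e^{-W}\|_{L^1(K_j)}\le1/j$. The hypotheses are translation-invariant linear inequalities, so they are preserved. We have $V_j\to V$ almost everywhere and $e^{-V_j}\le e^{-V}*\vartheta_j$, whence $e^{-V_j}\to e^{-V}$ in $L^1$. Now add normalizing constants.

The $V_j$ are locally uniformly bounded. Under the stated $L^p$ bound, $e^{-V_j/p}D^2u_j$ therefore converges weakly in $L^p_{\rm loc}$ to $e^{-V/p}D^2u$, and the bound persists by lower semicontinuity.

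Finally, let $|x_j|\to\infty$, $x_j/|x_j|\to e$, and $\nabla u(x_j)\to y$. Monotonicity gives $(y-\nabla u(x))\cdot e\ge0$ for all $x$. Thus $y$ maximizes $y\cdot e$ over $\overline K$, and this point is unique. Since a bounded change of $x_j$ does not affect $e$, we obtain~\eqref{infty}.
\end{proof}

Let the data be regular, and let $v\in C^{1,1}_{\rm loc}(\R^n)$ be strictly convex with $\nabla v(\R^n)\subset\overline K$. Since $\nabla v$ is injective, the area formula gives
\begin{equation}\label{mass}
\int_{\R^n}\rho_v\,dx\le1,\qquad\text{where }\rho_v=e^{-W(\nabla v)}\det D^2v.
\end{equation}
Note that $\rho_u=e^{-V}$.

For positive definite $A$ and $B$, let $\sigma_1\le\dots\le\sigma_n$ be the eigenvalues of $B^{-1}A$. For $0<t<1$,
\begin{equation}\label{det}
\det\big((1-t)B+tA\big)=(\det B)^{1-t}(\det A)^t\prod_j\frac{1-t+t\sigma_j}{\sigma_j^t},
\end{equation}
and each factor of the product is at least $1$. From $\sigma_1B\le A\le\sigma_nB$ we get
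\begin{equation}\label{ratio}
\sigma_1\le\|A\|/\|B\|\le\sigma_n,\qquad A[e]/B[e]\le\sigma_n\quad(e\ne0).
\end{equation}
Define
\[
\psi(\sigma)=\sigma-1-\log\sigma\ge0,\qquad \sD(A,B)=\sum_j\psi(\sigma_j).
\]
The next lemma is displacement convexity with its usual remainder; compare~\cite{M97,CE}.

\begin{lemma}\label{entropy}
Let $W$ be convex, and let $u$ and $v$ be the Brenier potentials from $\mu$ and $\mu'$ to $\nu$. Assume that both sets of data are regular and that $\log(d\mu'/d\mu)$ is bounded. Then
\[
\int\sD(D^2u,D^2v)\,d\mu'\le\int\log\frac{d\mu'}{d\mu}\,d\mu'.
\]
\end{lemma}

\begin{proof}
Put $v_t=(1-t)v+tu$. By~\eqref{det} and the convexity of $W$,
\[
\log\frac{\rho_{v_t}}{\rho_v}\ge t\log\frac{\rho_u}{\rho_v}+\sum_j\log\frac{1-t+t\sigma_j}{\sigma_j^t}.
\]
By Jensen's inequality and~\eqref{mass}, the left side has nonpositive integral against $\mu'=\rho_v\,dx$. Divide by $t$, let $t\downarrow0$, and apply Fatou's lemma.
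\end{proof}

\subsection{The semiconcave envelope}

Let $K$ be bounded, let $P\ge1$, and let $v$ be convex on $\R^n$ with subgradients in $\overline K$. Set
\begin{equation}\label{env}
v^P(x)=\sup\Big\{\sum_i\theta_i\Big(v(x_i)-\frac P2|x_i-x|^2\Big):\ \sum_i\theta_ix_i=x\Big\},
\end{equation}
where the supremum runs over finite convex combinations with all $\theta_i>0$.

The function $v^P-P|x|^2/2$ is the concave envelope of $v-P|x|^2/2$. The latter tends to $-\infty$ superlinearly, so the supremum is attained. We call a maximizing family $(\theta_i,x_i)$ a \emph{representation} of $x$, and write $s=\sum\theta_i|x_i-x|^2$. Keeping the increments $x_i-x$ fixed displays $v^P$ as a supremum of convex functions with subgradients in $\overline K$. Hence
\[
v^P\ge v,\qquad v^P\in C^{1,1},\qquad 0\le D^2v^P\le PI,\qquad\nabla v^P\in\overline K.
\]
The tangent plane of the concave envelope at $x$ touches $v-P|\cdot|^2/2$ from above at each $x_i$. Therefore $v$ is differentiable at $x_i$, and
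\begin{equation}\label{yi}
y_i:=\nabla v(x_i)=\nabla v^P(x)+P(x_i-x).
\end{equation}
In particular $|x_i-x|\le\diam K$, so $v\mapsto v^P$ is continuous for locally uniform convergence.

If $v^P(x)>v(x)$, then $s>0$, and the concave envelope is affine on a segment having $x$ as an interior point. Thus
\begin{equation}\label{top}
\|D^2v^P\|=P\quad\text{almost everywhere on }\{v^P>v\}.
\end{equation}
We will also use that
\begin{equation}\label{touch}
\sum_i\theta_iv(\,\cdot+x_i-x)-\frac{Ps}2\quad\text{touches $v^P$ from below at }x.
\end{equation}
Finally,~\eqref{H} and~\eqref{yi} give
\begin{equation}\label{curv}
\sum_i\theta_i\big(W_0(y_i)-V_0(x_i)\big)\ge W_0(\nabla v^P(x))-V_0(x)+\frac{P^2-1}2\,s.
\end{equation}

\begin{proposition}\label{tail}
Let the data be regular and satisfy~\eqref{H}. Put $T=\|D^2u\|$ and $\cA_P=\{u^P>u\}$, where $P\ge1$. Suppose that every $x\in\cA_P$ has a representation such that $\Sigma=\conv\{x_i\}$ satisfies
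\[
\osc_\Sigma f+\osc_{\conv\nabla u(\Sigma)}g\le\delta.
\]
Then $\{T>P\}\subset\cA_P$, and
\begin{equation}\label{cosh}
\int_{\cA_P}\cosh\Big(\frac12\log\frac TP\Big)d\mu\le e^\delta\mu(\cA_P).
\end{equation}
\end{proposition}

\begin{proof}
At a point outside $\cA_P$, the function $u^P$ touches $u$ from above, so $T\le P$ there. Let $\bar u=(u+u^P)/2$. Almost everywhere outside $\cA_P$, the first and second derivatives of $\bar u$ and $u$ agree, so $\rho_{\bar u}=e^{-V}$.

Let $x\in\cA_P$ be a point where $u^P$ is twice differentiable and~\eqref{top} holds. Write $A=D^2u(x)$, $B=D^2u^P(x)$, and $y=\nabla u(x)$. By~\eqref{touch}, $B\ge\sum\theta_iD^2u(x_i)>0$. Concavity of $\log\det$, equation~\eqref{MA}, and~\eqref{curv} give
\[
\log\det B\ge W_0(\nabla u^P(x))-V_0(x)+\sum_i\theta_i\big(g(y_i)-f(x_i)\big).
\]
Average this with $\log\det A=W_0(y)-V_0(x)+g(y)-f(x)$. The function $W_0$ is convex, $x$ lies in $\Sigma$, and $\nabla\bar u(x)=\frac12y+\frac12\sum\theta_iy_i$ lies in $\conv\nabla u(\Sigma)$. Hence
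\[
\tfrac12\log\det A+\tfrac12\log\det B\ge W(\nabla\bar u(x))-V(x)-\delta.
\]
For $t=1/2$, the factors in~\eqref{det} are $\cosh(\frac12\log\sigma_j)$. By~\eqref{ratio} and $\|B\|=P$, some $j$ has $|\log\sigma_j|\ge|\log(T/P)|$. Therefore
\[
\rho_{\bar u}\ge e^{-V-\delta}\cosh\Big(\frac12\log\frac TP\Big)\quad\text{almost everywhere on }\cA_P.
\]
Now~\eqref{cosh} follows from~\eqref{mass}.
\end{proof}

\subsection{An auxiliary transport problem}

The envelope gives no upper bound for $\rho_{u^P}$, and such a bound is needed to use Lemma~\ref{entropy}. We therefore change the source density where the Hessian reaches the threshold, and solve the equation again.

\begin{proposition}\label{aux}
Let the data be regular and satisfy~\eqref{H}, with $g=0$ and $0\le f\le d$. For $P>1$ and $\eta>0$, there are a locally Lipschitz function $f'$ and a probability measure $\mu'=Z^{-1}e^{-V_0-f'}dx$ with the following property. If $v$ is the Brenier potential from $\mu'$ to $\nu$, then
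\begin{equation}\label{auxprop}
f\le f'\le d,\qquad f'=f\ \text{ on }\{v^P=v\},\qquad 0\le v^P-v\le\eta.
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ be the set of convex functions $v$ with $v(0)=0$ and subgradients in $\overline K$. It is a compact convex subset of $C(\R^n)$ for locally uniform convergence. For $v\in X$, put
\[
f_v=f+(d-f)\min\{1,(v^P-v)/\eta\},
\]
and let $\mu_v$ be the probability measure proportional to $e^{-V_0-f_v}dx$. The map $v\mapsto\mu_v$ is continuous in total variation, by dominated convergence. So the map sending $v$ to the normalized Brenier potential from $\mu_v$ to $\nu$ is continuous from $X$ to $X$. The Schauder--Tychonoff theorem provides a fixed point $v$.

Take $f'=f_v$. This function is locally Lipschitz, so $v\in C^2$ and
\begin{equation}\label{auxeq}
\log\det D^2v=W_0(\nabla v)-V_0-f'-\log Z.
\end{equation}
Only the bound $v^P-v\le\eta$ remains to be proved. By~\eqref{env}, \eqref{infty}, and $|x_i-x|\le\diam K$, the difference $v^P-v$ tends to zero at infinity. Suppose that its maximum exceeds $\eta$, and let $x$ be a maximum point. Then $f'(x)=d$, $s>0$, and $\nabla v^P(x)=\nabla v(x)$. By~\eqref{touch}, $D^2v(x)\ge\sum\theta_iD^2v(x_i)$. Using~\eqref{auxeq} and~\eqref{curv}, we find
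\begin{align*}
0&\le\log\det D^2v(x)-\sum_i\theta_i\log\det D^2v(x_i)\\
&\le-\frac{P^2-1}2\,s+\sum_i\theta_if'(x_i)-d<0,
\end{align*}
which is impossible.
\end{proof}

\subsection{Higher integrability of the Hessian}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemma~\ref{approx}, we may assume that the data are regular. We can also remove $g$. Indeed, $\nabla u$ pushes $e^{-V_0-f+g(\nabla u)}dx$ to $e^{-W_0}\mathbf 1_K\,dy$. After normalization, the first of these measures has density between $e^{-d}$ and $e^d$ with respect to $\mu$. Its perturbation $f-g(\nabla u)$ is locally Lipschitz, with oscillation at most $d$. We therefore assume that $g=0$ and $0\le f\le d$.

Fix $P>1$ and $\eta>0$, and take $v$ and $\mu'$ from Proposition~\ref{aux}. Write
\[
T=\|D^2u\|,\qquad S=\|D^2v\|,\qquad\cA=\{v^P>v\},\qquad\sD=\sD(D^2u,D^2v).
\]
Since $Z=\int e^{f-f'}d\mu$, we have $e^{-d}\le Z\le1$ and $1-Z\le\mu(\cA)$. It follows that $e^{-d}\mu\le\mu'\le e^d\mu$, and that
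\[
\log\frac{d\mu'}{d\mu}\le-\log Z\le e^d\mu(\cA).
\]
Lemma~\ref{entropy} gives
\begin{equation}\label{energy}
\int\sD\,d\mu\le e^{2d}\mu(\cA).
\end{equation}

We next bound $\mu(\cA)$ by a tail of $T$. Define $0<c<c_1<1$ by
\[
\cosh(\tfrac12\log c_1)=2e^d,\qquad\psi(c/c_1)=4e^{4d}.
\]
Proposition~\ref{tail}, applied to $v$ and $\mu'$ with $\delta=d$, gives $\mu'(\cA\cap\{S\le c_1P\})\le\frac12\mu'(\cA)$. Hence
\[
\mu(\cA)\le2e^{2d}\mu\{S>c_1P\}.
\]
On $\{S>c_1P,\ T\le cP\}$, inequality~\eqref{ratio} gives $\sigma_1<c/c_1$, and so $\sD\ge4e^{4d}$. By~\eqref{energy}, this set has $\mu$-measure at most $\frac14e^{-2d}\mu(\cA)$. Combining these bounds, we obtain
\begin{equation}\label{active}
\mu(\cA)\le4e^{2d}\mu\{T>cP\},\qquad\int\sD\,d\mu\le4e^{4d}\mu\{T>cP\}.
\end{equation}

Now let $\eta\downarrow0$ along a sequence for which $v$ converges locally uniformly to some $v_0$. By~\eqref{auxprop}, $v^P$ has the same limit, so $D^2v_0\le PI$. Let $\zeta$ be continuous with compact support in $\{T>8P\}$, and $0\le\zeta\le1$. Using a partition of unity, write $\zeta$ as a finite sum of continuous functions $\zeta_l\ge0$, with unit vectors $e_l$ such that $D^2u[e_l]\ge T/2$ on the support of $\zeta_l$. We have $\psi(\sigma)\ge\sigma/2-1$ and $1/b\ge2/P-b/P^2$ for $\sigma,b>0$. On that support,~\eqref{ratio} therefore gives
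\[
\sD\ge\frac T{4D^2v[e_l]}-1\ge\frac T4\Big(\frac2P-\frac{D^2v[e_l]}{P^2}\Big)-1.
\]
The nonnegative measures $D^2v[e_l]\,dx$ converge weakly to $D^2v_0[e_l]\,dx\le P\,dx$, and $\zeta_lTe^{-V}$ is continuous with compact support. Thus
\[
\liminf_{\eta\downarrow0}\int\sD\,d\mu\ge\int\zeta\Big(\frac T{4P}-1\Big)d\mu\ge\frac1{8P}\int\zeta T\,d\mu.
\]
Taking the supremum over $\zeta$ and using~\eqref{active}, we arrive at
\begin{equation}\label{reverse}
\int_{\{T>8P\}}T\,d\mu\le C_0P\,\mu\{T>cP\}\qquad(P>1),\quad C_0=32e^{4d}.
\end{equation}

The choice $P=2$ shows that $\int T\,d\mu\le16+2C_0$. Put $\varepsilon=c^2/(16C_0)$ and $T_N=\min\{T,N\}$ for $N>16$. Multiply~\eqref{reverse} by $\varepsilon P^{\varepsilon-1}$ and integrate over $2<P<N/8$. This gives
\[
\int T\big((T_N/8)^\varepsilon-2^\varepsilon\big)\,d\mu\le\varepsilon C_0c^{-2}\int TT_N^\varepsilon\,d\mu=\frac1{16}\int TT_N^\varepsilon\,d\mu.
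\]
All these integrals are finite, and $8^{-\varepsilon}\ge1/8$. Hence $\int TT_N^\varepsilon d\mu\le32\int T\,d\mu$. Let $N\to\infty$.
\end{proof}

\section{Dimension-free \texorpdfstring{$W^{2,p}$}{W2,p} regularity}\label{S3}

\subsection{A threshold depending on the chord}

For two points, the penalty in~\eqref{env} is $P\varrho^2/2$. We now replace it by a function $U(\varrho)$, so that the threshold becomes $U'(\varrho)/\varrho$. If this threshold decreases with $\varrho$, a reflection improves the concavity inequality for $\log\det$.

\begin{lemma}\label{reflect}
Let $u\in C^2(\R^n)$ with $D^2u>0$, and let $U\in C^2((0,\infty))$ with $U',U''>0$. Suppose that $J[u]-U(\varrho)$, as a function of the points and the weights, has a maximum at $(x_1,x_2,\theta_1,\theta_2)$. Put $x_0=\theta_1x_1+\theta_2x_2$, $P=U'(\varrho)/\varrho$, and $A_i=D^2u(x_i)$. Then
\begin{gather}
\nabla u(x_i)=\nabla u(x_0)+P(x_i-x_0)\qquad(i=1,2),\label{first}\\
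\log\det A_0\ge\theta_1\log\det A_1+\theta_2\log\det A_2+\log\frac{U'(\varrho)}{\varrho\,U''(\varrho)}.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
Write $s=\varrho^2$ and $\Omega(s)=U(\sqrt s)$. At the maximum,
\[
2\Omega'=P,\qquad4s\Omega''=U''-P.
\]
Freeze this value of $P$ and set $q=u-P|x|^2/2$. The function being maximized equals
\[
J[q]+\big(Ps/2-\Omega(s)\big),
\]
and the bracket is stationary in $s$. The first-order conditions are thus
\[
\nabla q(x_1)=\nabla q(x_2)=\nabla q(x_0),\qquad q(x_1)-q(x_2)=\nabla q(x_0)\cdot(x_1-x_2).
\]
They imply~\eqref{first}. Subtracting an affine function from $q$ does not change $J[q]$. So we may assume that $\nabla q$ vanishes at the three points and that $q(x_1)=q(x_2)=0$.

Move $x_i$ with velocity $\xi_i$ and $\theta_1$ with velocity $\dot\theta$. Then $x_0$ has velocity $\xi_0=\theta_1\xi_1+\theta_2\xi_2+\dot\theta(x_1-x_2)$, and the second-order condition reads
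\begin{equation}\label{var}
\sum_{i=1}^2\theta_i(A_i-PI)[\xi_i]-(A_0-PI)[\xi_0]-\Omega''\dot s^2\le0.
\end{equation}
The choice $\xi_1=\xi_2$, $\dot\theta=0$ has $\dot s=0$ and gives $A_0\ge\theta_1A_1+\theta_2A_2$. This proves~\eqref{second} when $U''\ge P$.

Suppose that $U''<P$. Label the points so that $\theta_2\ge\theta_1$, write $x_1-x_2=re$ with $r>0$ and $|e|=1$, and put $\tau=\sqrt{P/U''}$. Given $\xi=\xi'+\ell e$ with $\xi'\perp e$, choose
\[
\xi_1=\xi'+\tau\ell e,\qquad\xi_2=\xi'-\tau\ell e,\qquad r\dot\theta=\ell\big(1+\tau(\theta_2-\theta_1)\big).
\]
Then $\xi_0=\xi$. Since $s=\theta_1\theta_2r^2$ and $(\theta_2-\theta_1)^2+4\theta_1\theta_2=1$,
\[
\dot s=(\theta_2-\theta_1)r^2\dot\theta+4\theta_1\theta_2r\tau\ell=r\ell(\tau+\theta_2-\theta_1).
\]
Thus $\dot s^2\ge r^2\tau^2\ell^2\ge4s\tau^2\ell^2$, and $-\Omega''\dot s^2\ge(P-U'')\tau^2\ell^2$. Substitution in~\eqref{var} yields
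\[
A_0[\xi]\ge\sum_{i=1}^2\theta_iA_i[\xi_i]+(P-U''\tau^2)\ell^2=\sum_{i=1}^2\theta_iA_i[\xi_i].
\]
The linear maps $\xi\mapsto\xi_i$ have determinants $\pm\tau$. Concavity of $\log\det$ now gives~\eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let
\[
F(r)=\int_r^\infty e^{-\cV}\frac{dt}t,\qquad G(r)=\int_r^\infty e^{-\cW}\frac{dt}t.
\]
Both are decreasing $C^1$ diffeomorphisms of $(0,\infty)$. Hence $k=G^{-1}\circ F$ is increasing, with $k(0+)=0$. We claim that
\begin{equation}\label{Jbound}
J[u]\le U(\varrho),\qquad\text{where }U(r)=\int_0^rk(t)\,dt.
\end{equation}
This inequality survives locally uniform limits, so we may assume that the data are regular.

For $\eta>0$, let $k_\eta=G^{-1}(e^{-\eta}F)$ and $U_\eta(r)=\int_0^rk_\eta$. Differentiation gives $k_\eta'>0$ and
\begin{equation}\label{ode}
\log\frac{k_\eta(r)}{r\,k_\eta'(r)}=\cV(r)-\cW(k_\eta(r))+\eta.
\end{equation}
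Suppose that $J[u]-U_\eta(\varrho)$ has a positive supremum. We have
\[
J[u]\le\theta_1\theta_2|x_1-x_2|\diam K=\sqrt{\theta_1\theta_2}\,\varrho\,\diam K,
\]
while $U_\eta(r)/r\to\infty$ as $r\to\infty$. Along a maximizing sequence, $\varrho$ is therefore bounded above, and both $\varrho$ and $\theta_1\theta_2$ are bounded away from zero. Consequently $|x_1-x_2|$ is bounded. By~\eqref{infty}, the points themselves are bounded. So the supremum is attained.

Apply Lemma~\ref{reflect} at a maximum point. By~\eqref{first}, the points $y_i=\nabla u(x_i)$ satisfy
\[
\theta_1y_1+\theta_2y_2=\nabla u(x_0),\qquad\sqrt{\theta_1\theta_2}\,|y_1-y_2|=P\varrho=k_\eta(\varrho).
\]
Equation~\eqref{MA} and hypothesis~\eqref{gap} give
\[
\log\det A_0-\sum_{i=1}^2\theta_i\log\det A_i\le\cV(\varrho)-\cW(k_\eta(\varrho)).
\]
This contradicts~\eqref{second} and~\eqref{ode}. Letting $\eta\downarrow0$ proves~\eqref{Jbound}.

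We return to general data. Take equal weights in~\eqref{Jbound} and use convexity. For every subgradient $y$ of $u$ at $x$,
\[
0\le u(x+h)-u(x)-y\cdot h\le2U(|h|).
\]
Since $U(r)=o(r)$, the function $u$ is differentiable, and hence $C^1$. Let $r=|x-x'|>0$, and let $e$ be a unit vector. Convexity gives
\[
u(x'+re)\ge u(x)+\nabla u(x)\cdot(x'-x)+r\nabla u(x')\cdot e.
\]
Comparison with the preceding upper bound, for $h=x'-x+re$, yields
\[
r\big(\nabla u(x')-\nabla u(x)\big)\cdot e\le2U(2r)\le4r\,k(2r).
\]
This is~\eqref{modulus}.

Finally, assume the Dini condition on $\cV$ and $\cW$, and let $I$ be the integral in~\eqref{frullani}. As $r\to0$, we have $k(r)\to0$, so $G(k(r))-F(k(r))\to I$. On the other hand,
\[
G(k(r))-F(k(r))=\int_r^{k(r)}e^{-\cV}\frac{dt}t=\log\frac{k(r)}r+o(1).
\]
Thus $2U(r)/r^2\to e^I$. By~\eqref{Jbound}, the second difference quotients of $u$ with step $r$ are at most $e^I+o(1)$, uniformly in the point and the direction. Hence $\|D^2u\|\le e^I$.
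\end{proof}

\subsection{Contraction of the Hessian tails}

\begin{proof}[Proof of Theorem~\ref{T2}]
We have $\sum\theta_i|x_i-x_0|\le\varrho$, and $\omega$ is concave and nondecreasing. So~\eqref{gap} holds with
\[
\cV(t)=t^2/2+\omega(t),\qquad\cW(t)=t^2/2-\omega(t).
\]
Since $\omega(t)\le\omega(1)(1+t)$, Theorem~\ref{T3} applies. In the Dini case,~\eqref{frullani} is exactly~\eqref{dini}.

For finite $p$, assume by Lemma~\ref{approx} that the data are regular. Constants below depend only on $p$ and $\omega$. For $r\ge1$, we have $F(r)\ge C^{-1}e^{-4r^2}$ and $G(r)\le Ce^{-r^2/4}$. Hence $k(r)\le C(1+r)$ for all $r$. With $k(0)=0$, it follows that
\[
r_P:=\sup\{r\ge0:Pr\le4k(2r)\}\longrightarrow0\quad\text{as }P\to\infty.
\]

Let $(\theta_i,x_i)$ be a representation of a point of $\cA_P$. By~\eqref{yi} and~\eqref{modulus},
\[
P|x_i-x_j|=|y_i-y_j|\le4k(2|x_i-x_j|).
\]
Thus $\Sigma=\conv\{x_i\}$ has diameter at most $r_P$, and $\conv\nabla u(\Sigma)$ has diameter at most $4k(2r_P)$. Proposition~\ref{tail} therefore holds with
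\[
\delta_P=\omega(r_P)+\omega\big(4k(2r_P)\big),
\]
which tends to zero as $P\to\infty$ at a rate determined by $\omega$.

Put $T=\|D^2u\|$ and $E=\cA_P\setminus\{P/2\le T\le2P\}$. Then $E$ contains $\{T>2P\}$. The integrand in~\eqref{cosh} is at least $1$ everywhere, and at least $3/\sqrt8>21/20$ on $E$. Consequently
\[
\tfrac1{20}\mu(E)\le(e^{\delta_P}-1)\mu(\cA_P)\le(e^{\delta_P}-1)\big(\mu(E)+\mu\{T\ge P/2\}\big).
\]
When $e^{\delta_P}-1\le1/40$, we can absorb $\mu(E)$ and obtain
\begin{equation}\label{contract}
\mu\{T>2P\}\le40(e^{\delta_P}-1)\,\mu\{T\ge P/2\}.
\end{equation}
Choose $t_0=t_0(p,\omega)\ge1$ such that $40(e^{\delta_P}-1)\le8^{-p-1}$ for all $P\ge2t_0$. Taking $P=2t$ in~\eqref{contract} gives
\[
\mu\{T\ge8t\}\le8^{-p-1}\mu\{T\ge t\}\qquad(t\ge t_0).
\]
By iteration, $\mu\{T\ge8^jt_0\}\le8^{-j(p+1)}$. Summing over $j$ gives $\int T^pd\mu\le(1+2\cdot8^p)\,t_0^p$.
\end{proof}

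\section{Remarks on Wiener space}\label{S4}

Let $\gamma$ be the standard Gaussian measure on $\R^{\mathbb N}$. We denote by $W^{j,r}(\gamma)$ its Sobolev spaces, in which derivatives are taken along $\ell^2$ and measured in the Hilbert--Schmidt norm. Suppose that $\nu$ has finite entropy with respect to $\gamma$. Feyel and \"Ust\"unel~\cite{FU} proved that the optimal plan from $\gamma$ to $\nu$ for the cost $|x-y|_{\ell^2}^2$ is unique, and is induced by a map $x+\nabla\phi(x)$ with $\phi\in W^{1,2}(\gamma)$. The second derivative estimates of~\cite{BK,FN} assume a weakly differentiable density. Theorem~\ref{T1} gives an estimate for measurable densities.

\begin{theorem}
Let $\nu=h\gamma$ be a probability measure with $a\le h\le ae^d$ for some $a>0$, and normalize $\phi$ to have mean zero. Then
\[
\|\phi\|_{W^{2,r}(\gamma)}\le C,
\]
where $r>1$ and $C$ depend only on $d$.
\end{theorem}

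\begin{proof}
Let $h_n$ be the conditional expectation of $h$ given the first $n$ coordinates. Let $u_n=|x|^2/2+\phi_n$ be the Brenier potential on $\R^n$ from the standard Gaussian to its multiple by $h_n$, where $\phi_n$ has mean zero. Theorem~\ref{T1} bounds $T_n=\|D^2u_n\|$ in $L^{1+\varepsilon}(\gamma)$ in terms of $d$. Almost everywhere,
\[
\log h_n(\nabla u_n)=\tfrac12|\nabla\phi_n|^2+x\cdot\nabla\phi_n-\log\det D^2u_n.
\]
We have $h_n\le e^d$, because $a\le1$. Gaussian integration by parts then gives the usual entropy bound~\cite{CE}
\[
\int\Big(\tfrac12|\nabla\phi_n|^2+\sD(D^2u_n,I)\Big)d\gamma\le d.
\]
The elementary inequality $(\sigma-1)^2\le2\max\{1,\sigma\}\psi(\sigma)$ yields
\[
|D^2\phi_n|_{\rm HS}^2\le2(1+T_n)\,\sD(D^2u_n,I).
\]
By the H\"older and Poincar\'e inequalities, $\phi_n$ is bounded in $W^{2,r}(\gamma)$ for $r=2(1+\varepsilon)/(2+\varepsilon)>1$.

The plans induced by $x+\nabla\phi_n(x)$ have marginals $\gamma$ and $h_n\gamma$, and $h_n\gamma\to\nu$. Their costs do not exceed the optimal cost from $\gamma$ to $\nu$, since projection decreases the cost. The cost is lower semicontinuous, so by uniqueness these plans converge weakly to the optimal plan. As the limit is induced by a map, each coordinate of $\nabla\phi_n$ converges in measure to the corresponding coordinate of $\nabla\phi$. Thus $\phi$ is the weak limit of $\phi_n$ in $W^{2,r}(\gamma)$, and it satisfies the same bound.
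\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} O. Alvarez, J.-M. Lasry, and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.
\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.
\bibitem{BK} V. I. Bogachev and A. V. Kolesnikov, \emph{Sobolev regularity for the Monge--Amp\`ere equation in the Wiener space}, Kyoto J. Math. 53 (2013), 713--738.
\bibitem{C90} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.
\bibitem{C92} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. 5 (1992), 99--104.
\bibitem{C00} L. A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.
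\bibitem{CZZ} R. Chen, X. Zhou, and R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation}, arXiv:2608.29484.
\bibitem{CFJ} M. Colombo, A. Figalli, and Y. Jhaveri, \emph{Lipschitz changes of variables between perturbations of log-concave measures}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017), 1491--1519.
\bibitem{CE} D. Cordero-Erausquin, \emph{Some applications of mass transport to Gaussian-type inequalities}, Arch. Ration. Mech. Anal. 161 (2002), 257--269.
\bibitem{CF} D. Cordero-Erausquin and A. Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. 39 (2019), 7101--7112.
\bibitem{DF} G. De Philippis and A. Figalli, \emph{$W^{2,1}$ regularity for solutions of the Monge--Amp\`ere equation}, Invent. Math. 192 (2013), 55--69.
\bibitem{DFS} G. De Philippis, A. Figalli, and O. Savin, \emph{A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Math. Ann. 357 (2013), 11--22.
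\bibitem{FN} S. Fang and V. Nolot, \emph{Sobolev estimates for optimal transport maps on Gaussian spaces}, J. Funct. Anal. 266 (2014), 5045--5084.
\bibitem{FMS} M. Fathi, D. Mikulincer, and Y. Shenfeld, \emph{Transportation onto log-Lipschitz perturbations}, Calc. Var. Partial Differential Equations 63 (2024).
\bibitem{FU} D. Feyel and A. S. \"Ust\"unel, \emph{Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space}, Probab. Theory Related Fields 128 (2004), 347--385.
\bibitem{GS} N. Gozlan and M. Sylvestre, \emph{Global regularity estimates for optimal transport via entropic regularisation}, preprint, 2025.
\bibitem{G1} M. Gw\'o\'zd\'z, \emph{Caffarelli estimates under Lipschitz perturbations}, preprint, 2026 (cited from memory).
\bibitem{G2} M. Gw\'o\'zd\'z, \emph{Dimension-free Lipschitz bounds for Brenier maps to compactly supported log-concave targets}, preprint, 2026 (cited from memory).
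\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.
\bibitem{KM} Y.-H. Kim and E. Milman, \emph{A generalization of Caffarelli's contraction theorem via (reverse) heat flow}, Math. Ann. 354 (2012), 827--862.
\bibitem{K10} A. V. Kolesnikov, \emph{Global H\"older estimates for optimal transportation}, Math. Notes 88 (2010), 678--695.
\bibitem{K13} A. V. Kolesnikov, \emph{On Sobolev regularity of mass transport and transportation inequalities}, Theory Probab. Appl. 57 (2013), 243--264.
\bibitem{Kor} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.
\bibitem{Lyu} Y. Lyu, \emph{Interior $W^{2,p}$ regularity for the sigma-$2$ equation}, arXiv:2609.08297.
\bibitem{Lyu2} Y. Lyu, \emph{$C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ regularity for the $2$-Hessian equation}, arXiv:2610.35839.
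\bibitem{M95} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.
\bibitem{M97} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.
\bibitem{Sch} T. Schmidt, \emph{$W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Adv. Math. 240 (2013), 672--689.
\bibitem{Wang} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995), 841--845.
\end{thebibliography}

\end{document}
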